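\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
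\newcommand{\Map}{\operatorname{Map}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\pt}{\operatorname{pt}}

\begin{document}

\title{Quantum periods of Fano manifolds of large index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Fano manifolds of bounded coindex and sufficiently large dimension are distinguished, up to deformation, by their quantum periods, and also by their symplectic structures. The main step is to show that they are all weighted complete intersections. As an application, we answer Mori's question on limits of hypersurfaces of prime degree when the dimension is large compared with the degree.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a Fano manifold of dimension $n$ over $\C$. Its \emph{index} is the largest integer $r$ such that $-K_X=rL$ for a line bundle $L$, and its \emph{coindex} is $n+1-r\ge 0$. The \emph{quantum period} of $X$ is the generating series
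\[
G_X(t)=1+\sum_{\beta\neq 0}\bigl\langle [\pt]\,\psi^{c_1(X)\cdot\beta-2}\bigr\rangle^X_{0,1,\beta}\;t^{c_1(X)\cdot\beta}
\]
of genus-zero descendant Gromov-Witten invariants. The classification programme of Coates-Corti-Galkin-Golyshev-Kasprzyk \cite{CCGGK} raises the question of when $G_X$ determines the deformation class of $X$. One can ask the same about the underlying symplectic manifold. In this paper we answer both questions for every coindex, in all sufficiently large dimensions.

\subsection{Rigidity theorem}
Two Fano manifolds are \emph{deformation equivalent} if they occur in a smooth projective family of Fano manifolds over a connected base. Two compact K\"ahler manifolds are \emph{symplectically deformation equivalent} if, after identifying them by a diffeomorphism, a K\"ahler form of one can be joined to a K\"ahler form of the other through symplectic forms.

\begin{theorem}[see \S\ref{subsec:proof}]
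\label{thm:main}
For every $c\ge 1$ there is an integer $n_0(c)$ such that, for Fano manifolds $X,X'$ of coindex at most $c$ and dimension at least $n_0(c)$, the following are equivalent:
\begin{itemize}
\item[(1)] $X$ and $X'$ are deformation equivalent;
\item[(2)] $X$ and $X'$ are symplectically deformation equivalent;
\item[(3)] $G_X=G_{X'}$;
\item[(4)] $\chi(X,-kK_X)=\chi(X',-kK_{X'})$ for all $k\in\Z$.
\end{itemize}
\end{theorem}

A Fano complete intersection of multidegree $(d_1,\dots,d_s)$ and dimension at least $3$ in projective space has coindex $\sum_j(d_j-1)$. The next result therefore applies to each multidegree in large dimension.

\begin{corollary}
\label{cor:Kahler}
Let $X$ be as in Theorem $\ref{thm:main}$, and let $X'$ be any compact K\"ahler manifold symplectically deformation equivalent to $X$. Then $X'$ is a Fano manifold deformation equivalent to $X$. If $X$ is a hypersurface of prime degree $p$ in projective space, then so is $X'$.
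\end{corollary}

In particular, a smooth projective specialization of hypersurfaces of prime degree $p$ and dimension at least $n_0(p-1)$ is a hypersurface. Mori \cite{Mori:wci} asked whether this holds in every dimension $\ge 3$.

These results rest on a description of the section ring.

\begin{theorem}[see \S\ref{subsec:ci}]
\label{thm:wci}
Let $X$ be a Fano manifold of index $r$, coindex at most $c$ and dimension at least $n_0(c)$, and write $-K_X=rL$. Then $R=\bigoplus_{m\ge 0}H^0(X,mL)$ is the quotient of a positively graded polynomial ring by a regular sequence of homogeneous elements. Thus $X$ is a weighted complete intersection.
\end{theorem}

\begin{remark}
The integer $n_0(c)$ given by the proof is computable but very large, and we make no claim below it. In particular we do not settle Mori's question in all dimensions. Some lower bound is needed in Theorem \ref{thm:wci}, as shown by the Grassmannian $\mathrm{Gr}(2,5)$ (coindex $2$) and the spinor tenfold (coindex $3$).
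\end{remark}

\begin{remark}[related works]
(1) Fano manifolds of coindex at most $3$ were classified by Kobayashi-Ochiai \cite{KO}, Fujita \cite{Fujita} and Mukai \cite{Mukai} (with Mella \cite{Mella}), and in that range Theorem \ref{thm:wci} can be read off from the lists. The classification proceeds by cutting $X$ with members of $|L|$, whose existence is already a difficult problem in higher coindex.

(2) Quantum periods were computed for all Fano threefolds by Coates-Corti-Galkin-Kasprzyk \cite{CCGK}, and they distinguish the $105$ families. The hypergeometric formula that we use is due to Givental \cite{Givental} for complete intersections in projective space, and to Przyjalkowski \cite{Przyjalkowski} for intersections of Cartier divisors in weighted projective space.

(3) By the Babylonian tower theorem of Barth and Van de Ven \cite{Barth,BV}, a submanifold of projective space whose dimension is large compared with its degree is a complete intersection. See Ionescu-Russo \cite{IR} and Erman-Sam-Snowden \cite{ESS} for other results towards Hartshorne's conjecture. These statements start from an embedding, with control on the degree of the variety or on its equations. In Theorem \ref{thm:wci} we are given neither a bound on $L^n$ nor any section of $L$.

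(4) Ottem-Schreieder \cite{OS} answered Mori's question for quintics of dimension at least $3$ and for septic threefolds; degrees $2$ and $3$ were known earlier.
\end{remark}

\subsection{Counting sections on a nilpotent group}
The heart of the proof is the estimate
\begin{equation}
\label{eq:intro_bound}
h^0(X,mL)\le B\binom{m+n}{n}\qquad(m\ge 0)
\end{equation}
with a constant $B$ that depends on the coindex but \emph{not on $n$}. The tangent directions of lines on $X$ span a distribution. Following Hwang-Mok \cite{HM98,HM02}, we consider its symbol algebra at a general point and the associated unipotent group $N$. The initial term of a section of $mL$ is a function on $N$ of degree at most $m$ along a large family of one-parameter subgroups and their translates. (For abelian $N$, these initial terms are the classical fundamental forms, cf.~\cite{FH}.) Although we cannot yet cut $X$ by hyperplanes, we can cut $N$ by kernels of characters until its dimension is bounded. There we apply the multiplicity estimate along chains of curves due to Nadel \cite{Nadel} and Campana \cite{Campana}.

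Since all but boundedly many roots of the Hilbert polynomial are known, the upper bound \eqref{eq:intro_bound} forces the \emph{lower} bound $h^0(X,L)\ge n-O(1)$. We then present $\Spec R$ as a finite flat cover of $\A^{n+1}$ of bounded degree. For large $n$, the fibre over the origin reappears over a non-zero point, above which $\Spec R$ is smooth. This last step is close in spirit to the existence of totally ramified points proved by Gaffney-Lazarsfeld \cite{GL}.

\subsection{Plan of the paper}
In \S\ref{sec:prelim} we state the known results that we use. In \S\ref{sec:lines} we prove \eqref{eq:intro_bound}. In \S\ref{sec:ring} we prove Theorem \ref{thm:wci}. In \S\ref{sec:period} we compute the quantum period and prove Theorem \ref{thm:main} and Corollary \ref{cor:Kahler}.

\section{Preliminaries}
\label{sec:prelim}
A Fano manifold of coindex $0$ is a projective space \cite{KO}, so it suffices to prove Theorem \ref{thm:wci} for each positive coindex separately. Until the end of \S\ref{sec:ring}, $X$ is a Fano manifold of dimension $n$ and coindex exactly $c\ge 1$. We write $-K_X=rL$ with $r=n+1-c$, and assume
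\[
n\ge M_0:=c^2+3c+1.
\]
Then $2r>n+2$, so $b_2(X)=1$ by Wi\'sniewski \cite{Wisniewski}, and $\Pic X=\Z L$.

\subsection{Lines}
\label{subsec:lines}
A \emph{line} is a map $u\colon\PP^1\to X$ with $\deg u^*L=1$. Through each point of $X$ there is a rational curve of anticanonical degree at most $n+1$ (Mori, see \cite[V.1]{Kollar:book}), and it is a line because $2r>n+1$. A map $u\colon \PP^1\to X$ is \emph{free} if $u^*T_X$ is globally generated. We use the following facts.
\begin{itemize}
\item[(L1)] All lines through a general point, and all rational curves through a very general point, are free. A general deformation of a free curve avoids any given closed subset of codimension at least $2$. See \cite[II.3]{Kollar:book}.
\item[(L2)] For general $x\in X$, the lines with $u(0)=x$, modulo reparametrization, form a smooth projective scheme of pure dimension $r-2$. They are immersed at $0$, and $u\mapsto[u'(0)]$ is a finite morphism to $\PP(T_xX)$. See Kebekus \cite[Theorems 3.3, 3.4]{Kebekus}.
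\end{itemize}
Hence, for general $x$, the tangent vectors of lines through $x$, together with $0$, form a closed cone $C_x\subset T_xX$ of pure dimension $r-1=n-c$. We do not assume that $\PP(C_x)$ is irreducible, smooth or linearly non-degenerate.

\subsection{Hilbert series}
\label{subsec:hilbert}
By Kodaira vanishing, $H^i(X,mL)=0$ for $0<i<n$ and all $m\in\Z$. Thus the section ring $R$ is Cohen-Macaulay of dimension $n+1$. We also have $h^0(X,mL)=\chi(X,mL)$ for $m>-r$. Taking $(n+1)$-st differences, we get
\begin{equation}
\label{eq:h}
\sum_{m\ge 0}h^0(X,mL)\,t^m=\frac{h_0+h_1t+\dots+h_ct^c}{(1-t)^{n+1}}
\end{equation}
with integers $h_j$ satisfying $h_0=1$, $h^0(X,L)=n+1+h_1$ and $L^n=\sum_jh_j$.

The complement of the vertex in $\Spec R$ is the complement of the zero section in the line bundle $L^{-1}$. It is therefore smooth, and $\C^\times$ acts on it freely with quotient $X$.

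\subsection{Base loci}
The next two results hold for any ample line bundle $L$ on a projective manifold $X$ of dimension $n$.
\begin{itemize}
\item[(B1)] (Fujita \cite[Chapter I, \S4]{Fujita}) We have $\dim\Bs|L|<n+L^n-h^0(X,L)$.
\item[(B2)] (the inductive step of Angehrn-Siu \cite{AS}; see \cite[\S6]{Kollar:pairs}, \cite[\S10.4]{PAG}) Let $\Delta\equiv\lambda L$ be an effective $\Q$-divisor such that $(X,\Delta)$ is log canonical but not klt at $x$, with non-klt locus of dimension $k\ge1$ at $x$. For any $\epsilon>0$ there is an effective $\Q$-divisor $\Delta'\equiv\lambda'L$ with $\lambda'<\lambda+k+\epsilon$ such that $(X,\Delta')$ is log canonical but not klt at $x$, with non-klt locus of dimension less than $k$ at $x$.
\end{itemize}

\section{Geometry of lines and a bound for sections}
\label{sec:lines}
In this section we prove the following estimate.

\begin{theorem}
\label{thm:bound}
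Set $B=M_0^{M_0}$. Then $h^0(X,mL)\le B\binom{m+n}{n}$ for all $m\ge0$.
\end{theorem}

\subsection{The symbol algebra}
Choose a dense Zariski open set $X^\circ\subset X$ over which all lines are free, (L2) holds, and the linear spans of the cones $C_x$ form a subbundle $D\subset T_{X^\circ}$. Put $D^0=0$, $D^1=D$ and $D^{i+1}=D^i+[D,D^i]$ for $i\ge1$. After shrinking $X^\circ$, all the $D^i$ are subbundles. We include a proof of the following known fact (cf.~\cite{HM98}).

\begin{lemma}
\label{lem:bracket}
We have $D^i=T_{X^\circ}$ for large $i$.
\end{lemma}
\begin{proof}
Otherwise $\bigcup_iD^i$ extends to a foliation of $X$ whose normal sheaf $\cN$ is torsion-free of rank $q>0$. By (L1), some line meeting $X^\circ$ avoids the singular locus of the foliation. It lies in a leaf, so the Bott connection makes the pullback of $\cN$ to this line flat. Since $\Pic X=\Z L$, it follows that $\det\cN$ is trivial. The surjection $T_X\to\cN$ then gives a non-zero holomorphic $q$-form on $X$, which is impossible on a Fano manifold.
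\end{proof}

Fix $x\in X^\circ$, and write $V=D_x$ and $C=C_x$. The bracket of vector fields makes
\[
\frn=\bigoplus_{i\ge1}\frn_i,\qquad \frn_i=D^i_x/D^{i-1}_x
\]
a graded nilpotent Lie algebra of dimension $n$, generated by $\frn_1=V$. Since $C\subset V$, we have
\[
e:=\dim[\frn,\frn]=n-\dim V\le c.
\]
Let $N$ be the unipotent group with Lie algebra $\frn$. For a subspace $W\subset V$, let $N_W\subset N$ be the subgroup with Lie algebra $W\oplus[\frn,\frn]$. We define
\[
A_m(W)=\bigl\{\varphi\in\C[N_W] : \deg_t\varphi(g\exp(t\alpha))\le m\ \text{ for all } g\in N_W,\ \alpha\in C\cap W\bigr\}
\]
for $m\ge0$, and $A_{-1}(W)=0$.

\subsection{Initial terms of sections}

\begin{proposition}
\label{prop:initial}
We have $h^0(X,mL)\le\dim A_m(V)$.
\end{proposition}
\begin{proof}
Let $\cO$ be the ring of holomorphic germs at $x$. Let $\cD^j$ be the left $\cO$-module of differential operators generated by the products $\xi_1\cdots\xi_s$, where $s\ge0$, $\xi_a$ is a germ of a section of $D^{i_a}$, and $\sum_ai_a\le j$. Then $\cD^i\cD^j\subset\cD^{i+j}$ and $[\cD^j,\cO]\subset\cD^{j-1}$, where $\cD^{-1}=0$. Put
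\[
F^j=\{f\in\cO : (Pf)(x)=0\text{ for all }P\in\cD^{j-1}\}.
\]
We have $F^0=\cO$, and $\bigcap_jF^j=0$ by Lemma \ref{lem:bracket}.

Let $f\in F^j$ and $\sum_ai_a=j$. The number $(\xi_1\cdots\xi_sf)(x)$ does not change if we add to $\xi_a$ a section of $D^{i_a-1}$, or a section of $D^{i_a}$ vanishing at $x$. So it depends only on the classes of the $\xi_a$ in $\frn_{i_a}$. These numbers respect the commutation relations of $\frn$, and hence define a linear form on the degree $j$ part of the enveloping algebra $U(\frn)$. This form vanishes exactly when $f\in F^{j+1}$. Let $U(\frn)$ act on $\C[N]$ by left-invariant differential operators. The pairing $(P,\varphi)\mapsto(P\varphi)(1)$ identifies $\C[N]$ with the graded dual of $U(\frn)$. We have thus obtained an injection
\[
\bigoplus_jF^j/F^{j+1}\hookrightarrow\C[N],\qquad f\mapsto\hat f.
\]

Embed $H^0(X,mL)$ in $\cO$ by a local trivialization of $L$. It suffices to show that $\hat f\in A_m(V)$ for $f\in H^0(X,mL)\cap F^j$. Take $\alpha\in C\setminus\{0\}$ and a line $u$ with $u(0)=x$ and $u'(0)=\alpha$. As $u$ is free, evaluation at $0$ is a smooth map $\Hom(\PP^1,X)\to X$ near $u$. We can therefore find a family of lines $\Phi\colon S\times\PP^1\to X$ over a small $(n-1)$-dimensional polydisc $S$, with central member $u$, which is a local biholomorphism at $(0,0)$. Let $t$ be the coordinate of $\PP^1$ and put $v=\Phi_*\partial_t$. Then $v$ is a germ of a section of $D$ with $v(x)=\alpha$.

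The bundle $\Phi^*L$ is the pullback of $\cO_{\PP^1}(1)$. Hence $\Phi^*f$ is a unit times a polynomial of degree at most $m$ in $t$, with coefficients holomorphic on $S$. It follows that
\[
v^{m+1}f=Qf\qquad\text{for some }Q\in\sum_{i\le m}\cO v^i\subset\cD^m.
\]
If $j\ge m+1$, then for $P\in\cD^{j-m-1}$ we get $(Pv^{m+1}f)(x)=(PQf)(x)=0$, because $PQ\in\cD^{j-1}$. Therefore $\alpha^{m+1}\hat f=0$. The same holds for $j\le m$ for degree reasons. Since the flow of the left-invariant field $\alpha$ is $g\mapsto g\exp(t\alpha)$, we conclude that $\hat f\in A_m(V)$.
\end{proof}

\subsection{Cutting by characters}

\begin{lemma}
\label{lem:cut}
Let $W'\subset W$ be a hyperplane containing no irreducible component of $C\cap W$. Then $\dim A_m(W)\le\dim A_{m-1}(W)+\dim A_m(W')$.
\end{lemma}
\begin{proof}
A linear form on $W$ with kernel $W'$ defines a homomorphism $\ell\colon N_W\to\C$ with kernel $N_{W'}$. Restriction maps $A_m(W)$ to $A_m(W')$, and an element of the kernel has the form $\ell\varphi$ with $\varphi\in\C[N_W]$. We have $\ell(g\exp(t\alpha))=\ell(g)+t\ell(\alpha)$. Hence $\deg_t\varphi(g\exp(t\alpha))\le m-1$ for all $\alpha\in C\cap W$ with $\ell(\alpha)\ne0$. Such $\alpha$ are dense in $C\cap W$, so $\varphi\in A_{m-1}(W)$.
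\end{proof}

Set $k=(c+1)^2$ and note that $k\le n-c\le\dim V$. Choose a general flag
\[
V=W_{n-e}\supset W_{n-e-1}\supset\dots\supset W_k,\qquad\dim W_i=i.
\]
Every component of $C\cap W_i$ has dimension at least $k-c\ge3$, so Lemma \ref{lem:cut} applies at each step. With $M:=k+e=\dim N_{W_k}\le M_0$, we obtain the coefficientwise inequality
\begin{equation}
\label{eq:cut}
\sum_m\dim A_m(V)\,t^m\ \le\ (1-t)^{-(n-M)}\sum_m\dim A_m(W_k)\,t^m .
\end{equation}

\begin{lemma}
\label{lem:generate}
The cone $C\cap W_k$ generates the Lie algebra $W_k\oplus[\frn,\frn]$.
\end{lemma}
\begin{proof}
We first show that $C\cap W_k$ spans $W_k$. Let $C_1,\dots,C_l$ be the components of $C$ and let $E_a$ be the span of $C_a$. A general hyperplane section of an irreducible non-degenerate projective variety of dimension at least $2$ is irreducible and spans the hyperplane. Hence $C_a\cap W_i$ spans $E_a\cap W_i$. Suppose that $\sum_a(E_a\cap W_i)=W_i$ for some $i>k$. Since $i>2c$, the space $E_1\cap E_a\cap W_i$ is non-zero, so it is not contained in the general hyperplane $W_{i-1}$. Thus
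\[
E_a\cap W_i\subset(E_a\cap W_{i-1})+(E_1\cap W_i).
\]
Summing over $a$ and intersecting with $W_{i-1}$ gives $\sum_a(E_a\cap W_{i-1})=W_{i-1}$. The claim follows by descending induction.

The algebra $\frn$ is generated in degree $1$, so $\frn_i=0$ for $i>e+1$. Therefore $[\frn,\frn]$ has a basis of $e$ iterated brackets, each involving at most $e+1$ elements of $V$. As $e(e+1)\le k$, there is a $k$-dimensional subspace of $V$ whose iterated brackets span $[\frn,\frn]$. This is an open condition on the subspace, so it holds for $W_k$.
\end{proof}

\subsection{Multiplicity estimate}

\begin{lemma}
\label{lem:mult}
We have $\dim A_m(W_k)\le M^M\binom{m+M}{M}$.
\end{lemma}
\begin{proof}
The space $A_m(W_k)$ is stable under left translations. It is therefore stable under right-invariant vector fields, and these span the tangent space of $N_{W_k}$ at every point. Let $0\ne\varphi\in A_m(W_k)$ and $\alpha\in C\cap W_k$. If $P$ is a product of fewer than $\mult_g\varphi-m$ right-invariant fields, then $P\varphi\in A_m(W_k)$ has multiplicity greater than $m$ at $g$. So it vanishes on the curve $g\exp(\C\alpha)$. This shows that
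\begin{equation}
\label{eq:mult}
\mult_{g\exp(t\alpha)}\varphi\ \ge\ \mult_g\varphi-m .
\end{equation}

By Lemma \ref{lem:generate}, no non-empty proper closed subset of $N_{W_k}$ is stable under right multiplication by all the $\exp(t\alpha)$. Raising the dimension of the image one step at a time, we find $\alpha_1,\dots,\alpha_M\in C\cap W_k$ such that the map
\[
\C^M\to N_{W_k},\qquad(t_1,\dots,t_M)\mapsto\exp(t_1\alpha_1)\cdots\exp(t_M\alpha_M)
\]
is dominant. Then \eqref{eq:mult} gives $\mult_1\varphi\le Mm$. Hence $A_m(W_k)$ injects into the space of $Mm$-jets at $1$, whose dimension is $\binom{Mm+M}{M}\le M^M\binom{m+M}{M}$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:bound}$]
By Lemma \ref{lem:mult}, the right-hand side of \eqref{eq:cut} is coefficientwise at most $M^M(1-t)^{-n-1}$. The conclusion follows from Proposition \ref{prop:initial}.
\end{proof}

\section{The section ring}
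\label{sec:ring}

\subsection{Existence of sections}

\begin{proposition}
\label{prop:sections}
There are positive integers $n_1,b$ depending only on $c$ such that, if $n\ge n_1$, then $L^n\le B$, $|L|\ne\varnothing$ and $\dim\Bs|L|\le b<n$.
\end{proposition}
\begin{proof}
Letting $m\to\infty$ in Theorem \ref{thm:bound} gives $L^n\le B$. By \eqref{eq:h}, the theorem also says that
\[
0\ \le\ \sum_{j=0}^ch_j\prod_{i=0}^{j-1}\frac{m-i}{m+n-i}\ \le\ B
\]
for all $m\ge0$. Take $m=an$ with $a=1,\dots,c+1$. As $n\to\infty$, the matrix of these $c+1$ linear forms in $h_0,\dots,h_c$ converges to the invertible Vandermonde matrix $\bigl((\frac a{a+1})^j\bigr)_{a,j}$. Hence there is an integer $B'$ depending only on $c$ such that $|h_j|\le B'$ once $n$ is large in terms of $c$. Then $h^0(X,L)\ge n+1-B'$, and (B1) gives $\dim\Bs|L|\le b:=B+B'$. We take $n_1>b$.
\end{proof}

From now on we assume $n\ge n_1$, and put $\mu=c+b(b+1)/2$.

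\begin{lemma}
\label{lem:free}
The line bundle $\mu L$ is globally generated.
\end{lemma}
\begin{proof}
It suffices to consider a point $y\in\Bs|L|$. Let $\frb$ be the base ideal of $|L|$ and let $\lambda$ be its log canonical threshold at $y$. We have $\lambda\le n$, because $\frb$ is contained in the maximal ideal of $y$. Take general $H_1,\dots,H_{n+1}\in|L|$ and set $\Delta=\frac\lambda{n+1}\sum_iH_i$. The multiplier ideals satisfy $\cJ(t\Delta)=\cJ(\frb^{t\lambda})$ for $0<t\le1$ (see \cite[\S9.2]{PAG}). So $(X,\Delta)$ is log canonical but not klt at $y$, and it is klt outside $\Bs|L|$.

Applying (B2) at most $b$ times, we obtain an effective $\Q$-divisor $\Delta'\equiv\lambda'L$ with
\[
\lambda'<n+\tfrac12b(b+1)+1=\mu+r
\]
such that $y$ is an isolated point of the zero scheme of $\cJ(\Delta')$. Since $\mu L-K_X-\Delta'$ is ample, Nadel vanishing gives $H^1(X,\mu L\otimes\cJ(\Delta'))=0$. Hence some section of $\mu L$ does not vanish at $y$.
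\end{proof}

\subsection{Proof of Theorem \ref{thm:wci}}
\label{subsec:ci}
General sections $x_1,\dots,x_{n-b}$ of $L$ have a common zero locus of dimension at most $b$. By Lemma \ref{lem:free}, general sections $y_0,\dots,y_b$ of $\mu L$ have no common zero on this locus. So $R$ is finite over the polynomial ring
\[
P=\C[x_1,\dots,x_{n-b},y_0,\dots,y_b].
\]
As $R$ is Cohen-Macaulay, it is a free graded $P$-module. Comparing Hilbert series at $t=1$, we find that its rank is $L^n\cdot\mu^{b+1}$. This is at most $\rho:=B\mu^{b+1}$, a number depending only on $c$.

Suppose that $n\ge\rho^3$. Choose a homogeneous basis $\{e_i\}$ of $R$ over $P$, and write $e_ie_j=\sum_la_{ij}^le_l$ with $a_{ij}^l\in P$ homogeneous. At most $\rho^3$ of the $a_{ij}^l$ are non-constant, and these vanish at the origin of $\Spec P=\A^{n+1}$. Since $\rho^3<n+1$, they have another common zero $p\ne0$. The multiplication tables over $p$ and over $0$ are then equal, so
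\[
R\otimes_P\C(p)\ \cong\ \overline R:=R/(x_1,\dots,x_{n-b},y_0,\dots,y_b).
\]
The ring $\overline R$ is local and Artinian. Thus a single point of $\Spec R$ lies over $p$. It is not the vertex, so its local ring is regular of dimension $n+1$, and $\overline R$ is the quotient of this ring by $n+1$ elements. Hence $\overline R$ is a complete intersection.

On the other hand, $\overline R$ is the quotient of the local ring of $R$ at the vertex by a regular sequence. That local ring is therefore a complete intersection too \cite[Theorem 2.3.4]{BH}. Write $R$ as the quotient of a positively graded polynomial ring by a homogeneous ideal. A minimal set of homogeneous generators of the ideal remains minimal at the origin, so it is a regular sequence there \cite[Theorem 2.3.3]{BH}, and hence in the polynomial ring. \qed

We take $n_0(c)$ to be the largest of the numbers $M_0,n_1,\rho^3$ attached to the coindices $1,\dots,c$.

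\section{Quantum periods and rigidity}
\label{sec:period}
In this section $X$ is a Fano manifold of coindex at most $c$ and dimension $n\ge n_0(c)$. By Theorem \ref{thm:wci} we have a presentation
\begin{equation}
\label{eq:presentation}
R=\C[z_0,\dots,z_{n+s}]/(F_1,\dots,F_s),\qquad\deg z_i=w_i>0,\quad\deg F_j=d_j.
\end{equation}
The adjunction formula gives $r=\sum_iw_i-\sum_jd_j$.

\subsection{Type and deformation class}

\begin{definition}
The \emph{type} of $X$ is the function
\[
\nu_X(a)=\#\{j:d_j=a\}-\#\{i:w_i=a\}\qquad(a\ge1).
\]
\end{definition}

The Hilbert series of $R$ is $\prod_a(1-t^a)^{\nu_X(a)}$, and the polynomials $1-t^a$ are multiplicatively independent. So the type and the Hilbert series determine each other. In particular, the type does not depend on the presentation.

\begin{lemma}
\label{lem:type}
If $\nu_X=\nu_{X'}$, then $X$ and $X'$ are deformation equivalent.
\end{lemma}
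\begin{proof}
We may add to a presentation a new variable $z$ of any weight, together with the equation $z=0$. So we can assume that the two presentations have the same weights $w_i$. They then have the same degrees $d_j$.

Consider the affine space of all tuples $F=(F_j)$ of these degrees. Call $F$ \emph{good} if, at every non-zero solution of $F=0$, the Jacobian matrix has rank $s$ and the stabilizer in $\C^\times$ is trivial. The tuples that are not good form the image of a closed subset under a projection with proper fibre $\PP(w_0,\dots,w_{n+s})$. Hence the good tuples form a Zariski open set, which is connected. Over it, the quotients $(\{F=0\}\setminus\{0\})/\C^\times$ form a smooth projective family, whose members are Fano by adjunction. By \S\ref{subsec:hilbert}, this family contains $X$ and $X'$.
\end{proof}

\subsection{The quantum period}
The degrees $d_j$ need not be divisible by the weights, so we include a proof of the following formula. It uses Givental's graph space \cite{Givental} and the description of point descendants as equivariant volumes of spaces of based quasimaps, as in Braverman \cite{Braverman}.

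\begin{proposition}
\label{prop:period}
We have $G_X(t)=\sum_{k\ge0}t^{rk}\prod_{a\ge1}\bigl((ak)!\bigr)^{\nu_X(a)}$.
\end{proposition}
\begin{proof}
Fix a very general point $x\in X$ and a lift $\tilde x=(\tilde x_i)\in\Spec R$. Let $\Map_k$ be the scheme of maps $f\colon\PP^1\to X$ of $L$-degree $k$ with $f(\infty)=x$. By (L1), it is smooth of dimension $rk$. Fix $k\ge1$, and let $Z_k$ be the scheme of tuples of polynomials
\[
u_i(\zeta)=\tilde x_i\zeta^{w_ik}+(\text{lower terms})\quad\text{such that}\quad F_j(u(\zeta))=0\text{ for all }j.
\]
It is defined in an affine space of dimension $k\sum w_i$ by $k\sum d_j$ equations. Let $\C^\times$ act by rescaling $\zeta$, keeping the leading coefficients fixed. Then the coefficients of $u_i$ have weights $1,\dots,w_ik$, and the equations coming from $F_j$ have weights $1,\dots,d_jk$.

A point of $Z_k$ amounts to a map $f\in\Map_{k'}$ with $k'\le k$, together with an effective divisor of degree $k-k'$ on $\A^1$ recording where $u$ passes through the vertex. The stratum with given $k'$ has dimension $rk'+k-k'$. This is less than $rk$ for $k'<k$, because $r\ge2$. Hence $Z_k$ is a complete intersection of dimension $rk$ containing $\Map_k$ as a dense open subscheme. Its equivariant volume, defined by localization at the unique fixed point, is
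\begin{equation}
\label{eq:volume}
z^{-rk}\,\frac{\prod_j(d_jk)!}{\prod_i(w_ik)!},
\end{equation}
where $z$ is the equivariant parameter.

Let $\Gamma_k$ be the stack of genus-zero stable maps to $X\times\PP^1$ of degree $(k,1)$ that have no bubble over $\infty$ and take the value $x$ there. It has virtual dimension $rk$ and contains $\Map_k$ as an unobstructed open substack. Its fixed locus is the space of one-pointed stable maps to $X$ of degree $k$ sending the marking to $x$, and the virtual normal bundle has Euler class $z(z-\psi)$. By virtual localization \cite{GP}, its equivariant volume is $z^{-rk}$ times the coefficient of $t^{rk}$ in $G_X$.

Embed $X$ in a projective space by a multiple of $L$. Both $Z_k$ and $\Gamma_k$ map properly and equivariantly to the affine space of based quasimaps to this projective space. The first map is finite, and the second is Givental's contraction \cite{Givental}. They agree on $\Map_k$, and they send the complements of $\Map_k$ into the image of $Z_k\setminus\Map_k$, which has dimension less than $rk$. Therefore $[Z_k]$ and $[\Gamma_k]_{\rm vir}$ have the same equivariant push-forward, and the volume of $\Gamma_k$ equals \eqref{eq:volume}.
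\end{proof}

\subsection{Proof of the rigidity theorem}
\label{subsec:proof}

\begin{proof}[Proof of Theorem $\ref{thm:main}$]
Condition (1) implies (2) by Ehresmann's theorem, and it implies (3) by the deformation invariance of Gromov-Witten invariants. Condition (2) implies (4) by Riemann-Roch, since Chern classes are constant along a path of symplectic forms. By Lemma \ref{lem:type}, it remains to show that each of (3) and (4) implies $\nu_X=\nu_{X'}$. Let $r,r'$ be the indices of $X,X'$.

Assume (3). By Proposition \ref{prop:period} we have $r=r'$, and $\prod_a((ak)!)^{\delta(a)}=1$ for all $k$, where $\delta=\nu_X-\nu_{X'}$. Suppose that $\delta\ne0$, and let $a$ be the largest integer with $\delta(a)\neq0$. Take a prime $p>a^2$ and put $k=\lceil p/a\rceil$. Then $(a-1)k<p\le ak<2p$, so the $p$-adic valuation of the product is $\delta(a)$. This is a contradiction.

Assume (4). Then $X$ and $X'$ have the same dimension $n$. The common polynomial, of degree $n$, vanishes at $-j/r$ for $0<j<r$ and at $-j/r'$ for $0<j<r'$. These are $r+r'-\gcd(r,r')-1$ distinct numbers. If $r\ne r'$, then $\gcd(r,r')\le c$ and there are at least $2n+1-3c>n$ roots, which is impossible. So $r=r'$. The fundamental line bundles of $X$ and $X'$ now have the same Hilbert polynomial, and hence the same Hilbert series by \S\ref{subsec:hilbert}. Thus $\nu_X=\nu_{X'}$.
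\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:Kahler}$]
Since $b_2(X)=1$ and symplectic classes are non-zero, $c_1$ remains a positive multiple of the symplectic class along any path of symplectic forms. Hence $X'$ is a Fano manifold with the same dimension and index as $X$, and Theorem \ref{thm:main} applies.

Let $X$ be a hypersurface of prime degree $p$. By the proof above, $\nu_{X'}=\nu_X$. This function takes the value $-(n+2)$ at $1$ and the value $1$ at $p$, and it vanishes elsewhere. Choose a presentation \eqref{eq:presentation} for $X'$ with the least number of variables, so that no $F_j$ has a linear term. Let $z_i$ be a variable of maximal weight $a$, and suppose that $a\ge2$. A non-zero point of the $z_i$-axis has non-trivial stabilizer, so it does not lie on the affine cone. Hence some $F_j$ contains a monomial $z_i^l$, where necessarily $l\ge2$. No variable has weight $la$, so $\nu_{X'}(la)>0$ and $la=p$. This contradicts the primality of $p$.

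Therefore all the weights are $1$, and no equation has degree $1$. The type now shows that there are $n+2$ variables and a single equation, of degree $p$.
\end{proof}

\end{document}
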